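\documentclass[12pt]{article}
\usepackage{mathtools,amssymb,amsthm,fullpage}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ah}{a_{\mathrm{hom}}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\let\leq\leqslant
\let\geq\geqslant

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Homogenisation of Percolation Networks\\ and the\\ Analyticity of the Effective Conductivity}
\author{Claude}
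\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the resistor network on $\Z^d$, $d\geq2$, whose edges independently have conductance $1$ with probability $p$ and conductance $h$ otherwise. For $h=0$, that is, for Bernoulli bond percolation, we prove that the effective conductivity is real-analytic on the whole supercritical interval $(p_c,1]$. The same follows for the diffusivity of the random walk on the infinite cluster. Both were known to be infinitely differentiable. More generally, around every density other than $p_c$ the effective conductivity extends holomorphically to a disc whose radius does not depend on $h$, even if $h$ tends to $0$ in a complex sector. This also gives analyticity for superconducting networks on $[0,p_c)$. The proof transfers the dependence on $p$ from the probability measure to an operator-valued conductivity. The compression of this conductivity to gradients stays invertible for complex $p$, uniformly in the volume, and a normal family argument then yields the result.
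\end{abstract}

\tableofcontents

\section{Introduction}\label{s:int}

This article concerns the dependence of the conductivity of a random resistor network on the density of its conducting edges. Let $d\geq 2$. Under $\Prob_p$, each edge of $\Z^d$ is open with probability $p$ and closed otherwise, independently of the other edges. Put $a_e=1$ for open and $a_e=h\in[0,1]$ for closed edges $e$. The \textbf{effective conductivity} is
\begin{equation}\label{eq:ahom}
 \ah(p,h)\coloneqq\inf_f\ \E_p\sum_{j=1}^d a_{\{0,\mathbf e_j\}}\big(\delta_{1j}+f\circ\tau_{\mathbf e_j}-f\big)^2 .
\end{equation}
Here $(\tau_x\omega)_e=\omega_{e+x}$ is the shift of a configuration $\omega$, and $f$ runs through the real functions of finitely many edges. For $h=0$ this is the basic model of conduction in a mixture of a conductor and an insulator; see \cite{Ki73} for the physics and \cite[Chapter 9]{JKO94} for the homogenisation theory. The function $\ah(\cdot,0)$ vanishes below the percolation threshold $p_c\in(0,1)$ and is positive above it, see \cite{CC86,GM90}. So it is singular at $p_c$. We show that it has no other singularity in $[0,1]$.

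The explicit case $d=1$, where $p_c=1$, indicates what to expect. There
\[
 \ah(p,h)=\frac{h}{1-(1-h)p}.
\]
For $h>0$ this is holomorphic near $[0,1]$, and its pole moves to $p_c$ as $h\to0$. In higher dimensions one has to exclude that complex singularities approach other real densities as well. The obstacle is that arbitrarily large, badly connected regions occur at every density in $(0,1)$.

For fixed $h>0$ the question is well understood. Holomorphy in $h$ goes back to \cite{B78,GoP83}. Analyticity in the density is treated by Bruno and Golden for the square lattice in \cite{BG90}, and by Duerinckx and Gloria for general uniformly elliptic Bernoulli perturbations in \cite{DG16}. These arguments use the ellipticity ratio and give no radius of convergence for $h=0$.

For $h=0$, the strongest result known to us is due to Gu and Zhao \cite{GZ25}. Extending work of Kozlov \cite{Ko89}, they prove that the conductivity and the diffusivity are infinitely differentiable in the supercritical phase. To the best of our knowledge, analyticity has remained open.

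Analyticity is known for geometric quantities. Kesten \cite{K81} proved it for the mean cluster size below $p_c$. Georgakopoulos and Panagiotis \cite{GP23} proved it for the density $\theta(p)$ of the infinite cluster above $p_c$. Such quantities are sums of probabilities of local events, and each term can be continued to complex $p$. No such formula is at hand for the conductivity, which is defined by a Dirichlet problem on the entire cluster.

Our starting point is the work of Waurick \cite{W22} on sign-changing coefficients, from which we take two ideas. The first, based on \cite{TW14}, is that a divergence form problem only sees the compression $\iota_0^*a\iota_0$ of its conductivity $a$ to gradients. The spectrum of this \textbf{inner operator} is called the \textbf{inner spectrum} of $a$. The second idea underlies the notion of holomorphic $G$-convergence. One embeds an ill-posed homogenisation problem into a holomorphic family, bounds the inverses of the inner operators uniformly, and identifies the limit by Montel's theorem and the identity theorem. The parameter in \cite{W22} is a shift $a-\lambda$, which here corresponds to $h$. We apply the same scheme to the density $p$.

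To do so we have to turn $p$ into a parameter of the coefficient. Write $p=\sin^2t$ and let $\psi(t)$ be the square root of the Bernoulli measure, viewed as a vector in $\ell_2$. Conjugating the conductivity with orthogonal maps $U(t)$ that take $\psi(t_0)$ to $\psi(t)$ has the desired effect. The obvious choice rotates each edge separately. It amounts to a density-dependent orthonormal basis, as used for the exclusion process in \cite{LOV01}. However, flipping one edge in a badly connected region can change the local energy by an arbitrarily large factor. We therefore construct another $U(t)$. Its generator alters a region only if the region is surrounded by well-behaved cubes, and it does so with an amplitude that is exponentially small in the volume of the region. On gradients, and after a change of unknowns, such an alteration changes the local energy by at most a polynomial factor. So the inner operator is perturbed only slightly.

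Several further tools are borrowed. Transporting a state with a quasi-local generator is the idea of quasi-adiabatic continuation \cite{HW05}. Our commutator expansion is a variant of Robinson's argument for quantum spin systems \cite{R68}. Good cubes are standard in percolation, and their use for extending potentials off the infinite cluster is familiar from \cite{AD18,GZ25}.

Section \ref{s:main} states the results. Section \ref{s:fin} introduces the finite networks, and Section \ref{s:abs} contains an abstract perturbation theorem. The geometric input is prepared in Sections \ref{s:cubes} and \ref{s:unknowns}. We construct $U(t)$ and prove the finite-volume estimate in Section \ref{s:wp}, and pass to the limit in Section \ref{s:hom}. Three longer arguments are deferred to Section \ref{s:proofs}. Section \ref{s:con} lists what remains open.

Scalar products are linear in the second argument. Distances and diameters in $\Z^d$ refer to the maximum norm unless we speak of the graph distance. A configuration is identified with its set of open edges. The \textbf{clusters} of a set of edges are its connected components, isolated vertices included. Open discs in $\C$ are denoted by $D(z,r)$.

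\section{The main theorems}\label{s:main}

The statements of this section are proved in Section \ref{s:hom}. Analyticity at an end point of an interval means that there is a holomorphic extension to a disc around that point.

\begin{theorem}\label{thm:main}
Let $d\geq2$. Then $p\mapsto\ah(p,0)$ is real-analytic on $(p_c,1]$.
\end{theorem}

In particular, the expansion of the conductivity in powers of $1-p$ has a positive radius of convergence.

Next, consider the random walk on the infinite cluster which crosses each open edge at rate $1$. Its diffusive limit is a Brownian motion whose covariance is the identity matrix times the \textbf{diffusivity} $2\ah(p,0)/\theta(p)$, see \cite{DFGW89,GZ25}. The function $\theta$ is positive on $(p_c,1]$ and, by \cite{GP23}, real-analytic there. This gives the following consequence.

\begin{corollary}
The diffusivity is real-analytic on $(p_c,1]$.
\end{corollary}

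Theorem \ref{thm:main} follows from an estimate that is uniform in the contrast. For $0<\alpha<\pi$ put
\[
 S_\alpha\coloneqq\{h\in\C;\ 0<|h|<1,\ |\arg h|<\alpha\}.
\]
Since $\alpha>\pi/2$ is allowed, the real part of the conductivity may change sign.

\begin{theorem}[see also Theorem \ref{thm:finite}]\label{thm:uniform}
Let $d\geq2$, $p_0\in[0,1]\setminus\{p_c\}$ and $0<\alpha<\pi$. Then there is $\varepsilon>0$ such that $\ah$ extends holomorphically to $D(p_0,\varepsilon)\times S_\alpha$, and on this set
\begin{equation}\label{eq:uniform}
 |\ah(p,h)-\ah(p_0,h)|\leq\tfrac12|\ah(p_0,h)|.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:uniform}
Let $d\geq2$.
\begin{enumerate}
\item[(a)] For each compact interval $I\subseteq[0,1]\setminus\{p_c\}$ there is $C>0$ such that
\[
 |\partial_p^k\log\ah(p,h)|\leq C^kk!\qquad(k\geq1,\ p\in I,\ 0<h<1).
\]
\item[(b)] The limit $\lim_{h\downarrow0}\ah(p,h)/h$ is finite and real-analytic on $[0,p_c)$.
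\item[(c)] The conclusion of Theorem \ref{thm:uniform} is false for $p_0=p_c$.
\end{enumerate}
\end{corollary}

The limit in (b) is the conductivity of the network in which open edges are superconducting and closed edges have conductance $1$.

\section{Finite networks}\label{s:fin}

From now on $p_0\in[0,1]\setminus\{p_c\}$ is fixed. We speak of the \textbf{supercritical case} if $p_0>p_c$ and of the \textbf{subcritical case} if $p_0<p_c$.

Let $\Lambda\coloneqq\{0,\ldots,N\}^d$, $N\geq3$, with edge set $E$, and let $\Omega\coloneqq\{0,1\}^E$. The boundary $\partial\Lambda$ consists of the vertices with a coordinate equal to $0$ or $N$. For $e=\{x,x+\mathbf e_j\}$ and $v\in\C^\Lambda$ put $\nabla_ev\coloneqq v(x+\mathbf e_j)-v(x)$. Let $V_0\subseteq\C^\Lambda$ be the space of functions vanishing on $\partial\Lambda$, and let $\iota_0\colon\nabla[V_0]\hookrightarrow\ell_2(E)$ be the embedding.

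It is convenient to modify a configuration $\omega\in\Omega$ at the boundary:
\[
 \omega^\circ\coloneqq\begin{cases}\omega\cup\{e\in E;\ e\subseteq\partial\Lambda\},&\text{supercritical case},\\
 \omega\setminus\{e\in E;\ e\cap\partial\Lambda\neq\emptyset\},&\text{subcritical case}.\end{cases}
\]
So $\partial\Lambda$ lies in a single cluster of $\omega^\circ$ in the first case, and consists of isolated vertices in the second. In $\Lambda$ we use the conductances $a_e(\omega)=1$ for $e\in\omega^\circ$ and $a_e(\omega)=h$ otherwise.

Let $h\in S_\alpha$ and $\gamma\coloneqq\cos(\alpha/2)>0$. Then
\begin{equation}\label{eq:sector}
 \Re\big(\e^{-\ii(\arg h)/2}a_e\big)\geq\gamma|a_e|\qquad(e\in E).
\end{equation}
Hence $\iota_0^*a\iota_0$ is invertible. With $\ell(x)\coloneqq x_1$, there is thus a unique $u_\omega\in\ell+V_0$ such that
\begin{equation}\label{eq:harm}
 \sum_{e\in E}a_e\,\overline{\nabla_ew}\,\nabla_eu_\omega=0\qquad(w\in V_0).
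\end{equation}
We define
\begin{align*}
 \mathcal E(\omega,h)&\coloneqq\sum_{e\in E}a_e\nabla_e\ell\,\nabla_eu_\omega=\sum_{e\in E}a_e|\nabla_eu_\omega|^2,\\
 a_N(p,h)&\coloneqq N^{-d}\sum_{\omega\in\Omega}p^{|\omega|}(1-p)^{|E|-|\omega|}\mathcal E(\omega,h).
\end{align*}
The function $a_N$ is a polynomial in $p$ whose coefficients are holomorphic on $S_\alpha$. By \eqref{eq:sector} we have $\gamma\sum_e|a_e||\nabla_eu_\omega|^2\leq|\mathcal E(\omega,h)|$. Together with the Cauchy--Schwarz inequality this gives
\begin{equation}\label{eq:apriori}
 |\mathcal E(\omega,h)|\leq\gamma^{-1}\sum_{e\in E}|a_e||\nabla_e\ell|^2\leq\gamma^{-1}(2N)^d.
\end{equation}

The next fact is standard. We include a proof in Section \ref{s:proofs} because of the modification at the boundary.

\begin{lemma}\label{lem:conv}
For $p\in[0,1]$ and $h\in(0,1)$ we have $a_N(p,h)\to\ah(p,h)$ as $N\to\infty$.
\end{lemma}

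\begin{remark}
At $h=0$ the inner operator degenerates in two ways. Each cluster that avoids $\partial\Lambda$ contributes the gradient of its indicator function to the kernel. In addition, the indicator function of a long dead end has energy $1$, although its gradient is large in $\ell_2(E)$. Section \ref{s:unknowns} deals with the first effect, and Section \ref{s:wp} with the second.
\end{remark}

\section{Abstract perturbations of local forms}\label{s:abs}

In this section we conjugate a sum of local forms with the flow of a sum of local generators. The error is measured in the energy seminorm, and the constants do not depend on the size of the system.

\begin{setting}\label{set:abs}
Let $E$ be a finite set and $\mathcal V$ a finite-dimensional Hilbert space. For $e\in E$ let $Q_e\in L(\mathcal V)$, and let $\|\cdot\|_e$ be a seminorm on $\mathcal V$ with $|\langle w,Q_ev\rangle|\leq\|w\|_e\|v\|_e$ for all $v,w\in\mathcal V$. Put
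\[
 Q\coloneqq\sum_{e\in E}Q_e,\qquad \|v\|_W^2\coloneqq\sum_{e\in W}\|v\|_e^2\quad(W\subseteq E).
\]
For $Y$ in a finite index set, let $K_Y\colon D(t_0,r_0)\to L(\mathcal V)$ be holomorphic, $W_Y\subseteq E$ and $k_Y\geq0$. Let $\kappa\in(0,1]$ and $b>0$. We assume the following for all $t,t'\in D(t_0,r_0)$.
\begin{enumerate}
\item[(a)] $K_Y(t)$ commutes with $Q_e$ if $e\notin W_Y$, and with $K_{Y'}(t')$ if $W_Y\cap W_{Y'}=\emptyset$.
\item[(b)] If $W\supseteq W_Y$, then $\|K_Y(t)v\|_W\leq k_Y\|v\|_W$ and $\|K_Y(t)^*v\|_W\leq k_Y\|v\|_W$ for all $v\in\mathcal V$.
\item[(c)] $\sum_{Y:\,e\in W_Y}k_Y\e^{2\kappa|W_Y|}\leq b$ for all $e\in E$.
\end{enumerate}
Put $K\coloneqq\sum_YK_Y$, and let $U$ be the holomorphic solution of $U'=KU$, $U(t_0)=1$.
\end{setting}

\begin{theorem}\label{thm:abs}
Assume Setting \ref{set:abs} and let $|t-t_0|<\min\{r_0,\kappa/(16b)\}$. Then
\[
 \big|\langle w,(U(t)^{-1}QU(t)-Q)v\rangle\big|\leq\frac{16b}{\kappa}\,|t-t_0|\,\|w\|_E\|v\|_E\qquad(v,w\in\mathcal V).
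\]
\end{theorem}

The proof is given in Section \ref{s:proofs}.

\section{Percolation networks -- good cubes}\label{s:cubes}

Let $L\geq4$ be an integer and $R\coloneqq L^4$. We take $N=nR$ with $n\geq4$ and cover $\Lambda$ by the cubes
\[
 B_z\coloneqq Rz+\{-2R,\ldots,2R\}^d,\qquad z\in\mathcal Z\coloneqq\{2,\ldots,n-2\}^d .
\]
For $x\in\Lambda$ define $z(x)\in\mathcal Z$ by $z(x)_j\coloneqq\min\{\max\{\lfloor x_j/R\rfloor,2\},n-2\}$. Then
\begin{equation}\label{eq:ball}
 \{y\in\Lambda;\ |y-x|\leq R\}\subseteq B_{z(x)}.
\end{equation}

The open clusters of a cube are formed with the edges of $\omega$ that lie in the cube. In the subcritical case we call $B_z$, and also $z$, \textbf{good} if all open clusters of $B_z$ have diameter less than $L$. In the supercritical case we call it \textbf{good} if
\begin{enumerate}
\item[(G1)] some open cluster of $B_z$, the \textbf{main cluster}, meets all faces of $B_z$;
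\item[(G2)] all other open clusters of $B_z$ have diameter less than $L$;
\item[(G3)] every vertex of $B_z$ has graph distance at most $L^2$ from the main cluster.
\end{enumerate}
Otherwise the cube is \textbf{bad}. This event depends only on the edges in $B_z$. Its probability is a polynomial in $p$ that does not depend on $z$ or $N$.

We use the following classical results. They are the only facts from percolation theory needed for Theorem \ref{thm:uniform}.

\begin{theorem}[{see \cite[Theorem 5.4 and Section 7.4]{G99} and \cite{PP96}}]\label{thm:perc}
Let $d\geq2$ and $p\neq p_c$. There are $c,C>0$ such that the following holds.
\begin{enumerate}
\item[(a)] If $p<p_c$, the cluster of the origin has diameter at least $m$ with probability at most $C\e^{-cm}$.
\item[(b)] If $p>p_c$, the probability that $\{-k,\ldots,k\}^d$ has an open cluster meeting all its faces tends to $1$ as $k\to\infty$. The probability that it has such a cluster and a second open cluster of diameter at least $m$ is at most $Ck^{2d}\e^{-cm}$.
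\end{enumerate}
\end{theorem}

For $d\geq3$, part (b) rests on \cite{GM90}. For $d=2$ it follows from (a) by planar duality.

\begin{lemma}\label{lem:good}
We have $\Prob_{p_0}(B_z\text{ is bad})\to0$ as $L\to\infty$.
\end{lemma}
\begin{proof}
As $R=L^4$, Theorem \ref{thm:perc} settles the subcritical case as well as (G1) and (G2). For (G3), let $x\in B_z$. If $L$ is large, the set of vertices of $B_z$ within graph distance $L^2$ of $x$ contains at least $c_dL$ disjoint cubes of side length $2L$, where $c_d>0$. Independently, each of these has its centre joined to its boundary with probability at least $\theta(p_0)>0$. Given (G1) and (G2), such a centre lies in the main cluster. So the probability that only (G3) fails is at most $(4R+1)^d(1-\theta(p_0))^{c_dL}$.
\end{proof}

For non-empty $Y\subseteq\mathcal Z$ and $k\in\N$ we put
\[
 \rho_Y(x)\coloneqq\frac{\dist(x,RY)}{R},\qquad E_k(Y)\coloneqq\{e\in E;\ \rho_Y\leq k\text{ at both ends of }e\},
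\]
and $W_Y\coloneqq E_{12}(Y)$. Note that
\begin{equation}\label{eq:size}
 |W_Y|\leq C_R|Y|,\qquad C_R\coloneqq d(24R+1)^d.
\end{equation}
We call $z\in\mathcal Z$ a \textbf{guard} of $Y$ if $6\leq\dist(z,Y)\leq10$. Then
\begin{equation}\label{eq:guard}
 4\leq\rho_Y\leq12\text{ on the cube of a guard},\qquad z(x)\text{ is a guard if }8\leq\rho_Y(x)<9.
\end{equation}
We write $\omega\sim_Y\omega'$ if $\omega$ and $\omega'$ agree outside $E_2(Y)$ and all guards of $Y$ are good in $\omega$. By \eqref{eq:guard}, the guards are then good in $\omega'$ too. Thus $\sim_Y$ is symmetric.

\section{Percolation networks -- a change of unknowns}\label{s:unknowns}

Functions that are constant on clusters have energy of order $|h|$. We rescale these directions, so that the energies of configurations $\omega\sim_Y\omega'$ become comparable uniformly in $h$. For this we need a projection $P_\omega\in L(\C^\Lambda)$ whose values are constant on the clusters of $\omega^\circ$, and whose gradient depends locally on $\omega$. Fix total orders $\prec$ on $\Lambda$ and on $E$.

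In the subcritical case, let $(P_\omega v)(x)$ be the value of $v$ at the first vertex of the $\omega^\circ$-cluster of $x$. Then $P_\omega^2=P_\omega$, and $P_\omega v=v$ on $\partial\Lambda$.

In the supercritical case we first join the clusters of $\omega^\circ$ to a tree. This is done in two steps.

\emph{First step.} A vertex is an \textbf{anchor} if its $\omega$-cluster in $\Lambda$ has diameter at least $L$ or meets $\partial\Lambda$. The other clusters of $\omega$ are called \textbf{small}; they are clusters of $\omega^\circ$ as well. For a cluster $\mathcal C$ of $\omega^\circ$, let $m(\mathcal C)$ be its graph distance from the set of anchors. If $1\leq m(\mathcal C)\leq L^2$, the \textbf{exit} of $\mathcal C$ is the first edge that joins $\mathcal C$ to a vertex at graph distance $m(\mathcal C)-1$ from the anchors. Let $\tilde\omega$ be the union of $\omega^\circ$ and all exits.

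The exits form a forest on the clusters of $\omega^\circ$. Indeed, $m$ strictly decreases along an exit, so a cluster with maximal $m$ on a cycle would have two exits.

\emph{Second step.} Let $\hat\omega$ consist of $\tilde\omega$ and all edges $e$ whose ends are not connected in $\tilde\omega\cup\{f;\ f\prec e\}$. This is Kruskal's algorithm, and it adds a spanning tree on the clusters of $\tilde\omega$. Hence $\hat\omega$ connects all of $\Lambda$, and $\hat\omega\setminus\omega^\circ$ is a spanning tree on the clusters of $\omega^\circ$.

Consequently, for $v\in\C^\Lambda$ there is exactly one function $P_\omega v$ with
\begin{equation}\label{eq:P}
 P_\omega v=0\text{ on }\partial\Lambda,\qquad\nabla P_\omega v=0\text{ on }\omega^\circ,\qquad\nabla P_\omega v=\nabla v\text{ on }\hat\omega\setminus\omega^\circ .
\end{equation}
Again $P_\omega^2=P_\omega$. The first step is local and already connects the good regions:

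\begin{lemma}\label{lem:exits}
In the supercritical case, let $e=\{x,y\}\in E$.
\begin{enumerate}
\item[(a)] Whether $e\in\tilde\omega$ depends only on the edges within distance $R$ of $x$.
\item[(b)] If $B_{z(x)}$ is good, then $x$ and $y$ are joined by a path of $\tilde\omega$ in $B_{z(x)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The edges within distance $L$ of a vertex decide whether it is an anchor and, if it is not, determine its cluster. The exit of a small cluster is determined by the anchors within graph distance $L^2$ of the cluster. Finally, $L^2+2L+1\leq R$.

(b) Put $B\coloneqq B_{z(x)}$. We join $y$ to the main cluster of $B$; the same argument applies to $x$. The main cluster consists of anchors, so by (G3) the cluster of $y$ has $m\leq L^2$. Starting at $y$, we pass through at most $L^2$ small clusters and their exits and arrive at an anchor $y'$. This path stays within distance $L^3$ of $y$.

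Since $1+L^3+L\leq R$, both the path and the $L$-neighbourhood of $y'$ in $\Lambda$ lie in $B$, by \eqref{eq:ball}. So the open cluster of $y'$ in $B$ has diameter at least $L$ or meets $\partial\Lambda$. In the first case it is the main cluster, by (G2). In the second case it meets a face of $B$ that is contained in $\partial\Lambda$. All edges of this face belong to $\omega^\circ$, and the main cluster meets the face by (G1).
\end{proof}

We return to both cases. For $h\in S_\alpha$ put $s\coloneqq|h|^{1/2}\in(0,1)$ and
\[
 T_\omega\coloneqq1+(s^{-1}-1)P_\omega,\qquad\text{so that}\qquad T_\omega^{-1}=1+(s-1)P_\omega .
\]
With $\beta\coloneqq1$ in the supercritical and $\beta\coloneqq s^{-1}$ in the subcritical case, we have
\begin{equation}\label{eq:beta}
 T_\omega v=\beta v\quad\text{on }\partial\Lambda\qquad(\omega\in\Omega,\ v\in\C^\Lambda).
\end{equation}
The weighted gradient in the new unknown is
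\[
 (M_\omega v)_e\coloneqq|a_e(\omega)|^{1/2}\nabla_eT_\omega v=\begin{cases}\nabla_ev,&e\in\omega^\circ,\\ s\nabla_ev+(1-s)\nabla_eP_\omega v,&e\notin\omega^\circ.\end{cases}
\]
The following proposition is the geometric core of the article. It is proved in Section \ref{s:proofs}.

\begin{proposition}\label{prop:geo}
Let $\omega\sim_Y\omega'$, $h\in S_\alpha$ and $v\in\C^\Lambda$. Then
\begin{enumerate}
\item[(a)] $(M_{\omega'}v)_e=(M_\omega v)_e$ for all $e\notin E_8(Y)$, in particular for all $e\notin W_Y$;
\item[(b)] $\|M_{\omega'}v\|_{\ell_2(W_Y)}\leq6|W_Y|^2\,\|M_\omega v\|_{\ell_2(W_Y)}$.
\end{enumerate}
\end{proposition}

\section{Complex densities -- well-posedness}\label{s:wp}

Let $H\coloneqq\ell_2(\Omega)=\bigotimes_{e\in E}\C^2$. We regard $A\in L(H)$ as a matrix indexed by configurations. We write $A^\top$ for its transpose, $\overline A$ for its entrywise conjugate, and $[A]$ for the matrix of the absolute values of its entries. For $t\in\C$ put
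\[
 \varphi(t)\coloneqq\begin{pmatrix}\cos t\\ \sin t\end{pmatrix},\qquad\psi(t)\coloneqq\bigotimes_{e\in E}\varphi(t),\qquad J\coloneqq\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Then $\varphi'=J\varphi$, $\varphi^\top\varphi=1$ and $\varphi^\top J\varphi=0$. Moreover,
\begin{equation}\label{eq:F}
 F(t)\coloneqq N^da_N(\sin^2t,h)=\sum_{\omega\in\Omega}\psi(t)_\omega^2\,\mathcal E(\omega,h).
\end{equation}
Let $J_e$ act as $J$ on the factor $e$. For $X\subseteq E$, let $\Pi_X(t)$ act as $\varphi(t)\varphi(t)^\top$ on each factor in $X$. Both act as the identity on the remaining factors.

We now fix the constants. Call $z,z'\in\mathcal Z$ \textbf{adjacent} if $|z-z'|\leq10$, and let $\mathcal Y$ be the family of non-empty subsets of $\mathcal Z$ that are connected in this sense. As this graph has bounded degree, there is $\nu=\nu(d)$ such that at most $\nu^m$ members of $\mathcal Y$ of size $m$ contain a given point. Choose $\delta=\delta(d)\in(0,1)$ with
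\begin{equation}\label{eq:delta}
 2\e\nu\,\delta^{5^{-d}/2}\leq\tfrac12 .
\end{equation}
By Lemma \ref{lem:good} we can fix $L$ such that $\Prob_{p_0}(B_z\text{ is bad})<\delta$. Let $t_0\in[0,\pi/2]$ satisfy $\sin^2t_0=p_0$. Put $\mu(t)\coloneqq|\cos t|^2+|\sin t|^2$ and $q(t)\coloneqq|\sin t|^2/\mu(t)\in[0,1]$. By continuity there is $r_0>0$ such that
\begin{equation}\label{eq:r0}
 1\leq\mu(t)^{C_R}\leq2,\qquad\Prob_{q(t)}(B_z\text{ is bad})\leq\delta\qquad(t\in D(t_0,r_0)).
\end{equation}
None of these choices depends on $N$ or $h$.

For $e\in E$ let $Y_e^0\coloneqq\{z\in\mathcal Z;\ e\subseteq B_z\}$. This set is non-empty and consists of at most $5^d$ mutually adjacent points. Let $Y_e(\omega)\in\mathcal Y$ be the component of
\[
 Y_e^0\cup\{z\in\mathcal Z;\ z\text{ is bad in }\omega\}
\]
that contains $Y_e^0$. For $Y\in\mathcal Y$ with $Y\supseteq Y_e^0$, let $\chi_{e,Y}\in L(H)$ be multiplication by the indicator function of $\{Y_e=Y\}$. This event says that all points of $Y\setminus Y_e^0$ are bad and that all points outside $Y$ adjacent to $Y$ are good. So it depends only on the edges in $W_Y\setminus\{e\}$, and it implies that all guards of $Y$ are good. Define
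\[
 A_{e,Y}(t)\coloneqq J_e\,\chi_{e,Y}\,\Pi_{E_2(Y)}(t),\qquad K_Y(t)\coloneqq\sum_{e:\,Y_e^0\subseteq Y}\big(A_{e,Y}(t)-A_{e,Y}(t)^\top\big),
\]
and $K\coloneqq\sum_{Y\in\mathcal Y}K_Y$. Every edge in the sum defining $K_Y$ belongs to $E_2(Y)$.

\begin{lemma}\label{lem:K}
Let $t\in D(t_0,r_0)$ and $Y\in\mathcal Y$.
\begin{enumerate}
\item[(a)] $K(t)^\top=-K(t)$ and $K(t)\psi(t)=\psi'(t)$.
\item[(b)] $K_Y(t)$ acts only on the factors in $W_Y$. Its entry at $(\omega',\omega)$ vanishes unless $\omega\sim_Y\omega'$.
\item[(c)] $\|[K_Y(t)]\|\leq m_Y\coloneqq2|W_Y|\,2^{|Y|}\,\delta^{(5^{-d}|Y|-1)/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $X\coloneqq E_2(Y)$ and suppress $t$.

(a) The first identity holds by construction. Since $\Pi_X\psi=\psi$, we have $A_{e,Y}\psi=J_e\chi_{e,Y}\psi$. Next, $\Pi_X=\Pi_X\Pi_{\{e\}}$, the operator $\Pi_{\{e\}}$ commutes with $\chi_{e,Y}$, and $\Pi_{\{e\}}J_e\psi=0$. Therefore
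\[
 A_{e,Y}^\top\psi=-\Pi_X\chi_{e,Y}J_e\psi=0 .
\]
As $\sum_Y\chi_{e,Y}=1$, we obtain $K\psi=\sum_eJ_e\psi=\psi'$.

(b) The first claim is clear. If the entry of $A_{e,Y}$ at $(\omega',\omega)$ is non-zero, then $\omega$ and $\omega'$ agree outside $X$ and $Y_e(\omega')=Y$. Hence $\omega'\sim_Y\omega$, and this relation is symmetric.

(c) Let $\mathcal B$ be the event that all points of $Y\setminus Y_e^0$ are bad. It depends only on the edges in $X$, and $\chi_{e,Y}\leq\1_{\mathcal B}$. The matrix $[J_e]$ is a permutation matrix. The matrix $\1_{\mathcal B}[\Pi_X]$ is a tensor product of the identity with a matrix of rank at most one. Writing $\psi_X\coloneqq\bigotimes_{f\in X}\varphi$, we get
\[
 \|[A_{e,Y}]\|\leq\|\1_{\mathcal B}\psi_X\|\,\|\psi_X\|=\mu^{|X|}\,\Prob_q(\mathcal B)^{1/2}.
\]
Some residue class modulo $5\Z^d$ contains at least $5^{-d}|Y|-1$ points of $Y\setminus Y_e^0$, and their cubes are disjoint. So $\Prob_q(\mathcal B)\leq\delta^{5^{-d}|Y|-1}$. Also $\mu^{|X|}\leq2^{|Y|}$, by \eqref{eq:size} and \eqref{eq:r0}. It remains to sum over at most $|W_Y|$ edges.
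\end{proof}

Let $\mathcal V\coloneqq\C^\Lambda\otimes H$ and $\mathcal V_0\coloneqq V_0\otimes H$. An element $v\in\mathcal V$ is a family $(v_\omega)_{\omega\in\Omega}$ in $\C^\Lambda$, or equally a function from $\Lambda$ to $H$. Operators on $H$ act on $\mathcal V$ pointwise in $\Lambda$. In particular, they leave $\mathcal V_0$ invariant. Define $M_e\colon\mathcal V\to H$ by $(M_ev)_\omega\coloneqq(M_\omega v_\omega)_e$, and let $\zeta_e\in L(H)$ be multiplication by $a_e/|a_e|$. Put
\[
 Q_e\coloneqq M_e^*\zeta_eM_e,\qquad\|v\|_e\coloneqq\|M_ev\|_H .
\]
Then $|\langle w,Q_ev\rangle|\leq\|w\|_e\|v\|_e$, and $Q=\sum_eQ_e$ satisfies
\begin{equation}\label{eq:Q}
 \langle w,Qv\rangle=\sum_{\omega\in\Omega}\sum_{e\in E}a_e(\omega)\,\overline{\nabla_eT_\omega w_\omega}\;\nabla_eT_\omega v_\omega .
\end{equation}

\begin{lemma}\label{lem:setting}
These objects satisfy Setting \ref{set:abs}, with $\kappa$ and $b$ independent of $N$ and $h$.
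\end{lemma}
\begin{proof}
Put $k_Y\coloneqq6|W_Y|^2m_Y$ and $\kappa\coloneqq1/(2C_R)$. Let $G$ be $K_Y(t)$ or $K_Y(t)^*$. Parts (b) and (c) of Lemma \ref{lem:K} apply to both.

(a) Let $e\notin W_Y$. Lemma \ref{lem:K}(b) and Proposition \ref{prop:geo}(a) give $M_eG=GM_e$ and $\zeta_eG=G\zeta_e$. Since this holds for both choices of $G$, the operator $K_Y(t)$ commutes with $Q_e$. The second assertion holds because operators acting on disjoint sets of factors commute.

(b) For each $\omega'\in\Omega$, Proposition \ref{prop:geo}(b) yields
\begin{align*}
 \|M_{\omega'}(Gv)_{\omega'}\|_{\ell_2(W_Y)}&\leq\sum_\omega|G(\omega',\omega)|\,\|M_{\omega'}v_\omega\|_{\ell_2(W_Y)}\\
 &\leq6|W_Y|^2\sum_\omega|G(\omega',\omega)|\,\|M_\omega v_\omega\|_{\ell_2(W_Y)} .
\end{align*}
Taking the $\ell_2$-norm in $\omega'$ and using Lemma \ref{lem:K}(c), we obtain $\|Gv\|_{W_Y}\leq k_Y\|v\|_{W_Y}$. For $e\notin W_Y$ we have $\|Gv\|_e=\|GM_ev\|_H\leq m_Y\|v\|_e$. The two bounds together give (b).

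(c) If $e\in W_Y$, then $Y$ contains one of at most $25^d$ points determined by $e$. Hence, by \eqref{eq:size} and \eqref{eq:delta},
\[
 \sum_{Y:\,e\in W_Y}k_Y\e^{2\kappa|W_Y|}\leq12\cdot25^d\,C_R^3\,\delta^{-1/2}\sum_{m\geq1}m^32^{-m}\eqqcolon b.\qedhere
\]
\end{proof}

We can now prove the finite-volume form of Theorem \ref{thm:uniform}.

\begin{theorem}\label{thm:finite}
Let $0<\alpha<\pi$. There is $\varepsilon>0$ such that for all $N=nR$ with $n\geq4$,
\[
 |a_N(p,h)-a_N(p_0,h)|\leq\tfrac12|a_N(p_0,h)|\qquad(p\in D(p_0,\varepsilon),\ h\in S_\alpha).
\]
\end{theorem}
\begin{proof}
Let $U$ solve $U'=KU$, $U(t_0)=1$, in $L(H)$. By Lemma \ref{lem:K}(a),
\[
 U(t)^\top U(t)=1,\qquad U(t)\psi(t_0)=\psi(t).
\]
In particular, $(U(t)^{-1})^*=\overline{U(t)}$. Define
\[
 \mathfrak q_t(w,v)\coloneqq\langle w,U(t)^{-1}QU(t)v\rangle=\langle\overline{U(t)}w,QU(t)v\rangle .
\]
Recall $\gamma=\cos(\alpha/2)$ and put $\eta\coloneqq\gamma^2/8$. By Theorem \ref{thm:abs} and Lemma \ref{lem:setting} there is $r_1\in(0,r_0]$, independent of $N$ and $h$, such that
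\begin{equation}\label{eq:pert}
 |(\mathfrak q_t-\mathfrak q_{t_0})(w,v)|\leq\eta\|w\|_E\|v\|_E\qquad(t\in D(t_0,r_1),\ v,w\in\mathcal V).
\end{equation}
Fix such a $t$. We have $|\mathfrak q_{t_0}(w,v)|\leq\|w\|_E\|v\|_E$, and $|\mathfrak q_{t_0}(v,v)|\geq\gamma\|v\|_E^2$ by \eqref{eq:sector}. Hence
\begin{equation}\label{eq:coer}
 |\mathfrak q_t(w,v)|\leq\tfrac32\|w\|_E\|v\|_E,\qquad|\mathfrak q_t(v,v)|\geq\tfrac\gamma2\|v\|_E^2 .
\end{equation}
Restricted to $\mathcal V_0$, this is the uniform invertibility of the inner operator.

Next we express $F(t)$ through $\mathfrak q_t$. Put
\[
 v(t)\coloneqq U(t)^{-1}\big(\psi(t)_\omega\,T_\omega^{-1}u_\omega\big)_{\omega\in\Omega},\qquad v_0\coloneqq v(t_0).
\]
By \eqref{eq:beta}, $v(t)$ has the boundary values $\beta^{-1}\ell\otimes\psi(t_0)$. These do not depend on $t$, so $g\coloneqq v(t)-v_0\in\mathcal V_0$. From \eqref{eq:Q}, \eqref{eq:beta} and \eqref{eq:harm} we get
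\begin{equation}\label{eq:solves}
 \mathfrak q_t(w,v(t))=0\qquad(w\in\mathcal V_0).
\end{equation}
Since $\psi(t_0)$ is real, $w\coloneqq\overline{U(t)}v_0$ has the boundary values $\beta^{-1}\ell\otimes\overline{\psi(t)}$. Thus $T_\omega w_\omega\in\overline{\psi(t)_\omega}\,\ell+V_0$ for all $\omega$. Now \eqref{eq:Q}, \eqref{eq:harm} and \eqref{eq:F} give
\[
 \mathfrak q_t(v_0,v(t))=\sum_{\omega\in\Omega}\psi(t)_\omega^2\,\mathcal E(\omega,h)=F(t).
\]
At $t=t_0$ this shows $|F(t_0)|\geq\gamma\|v_0\|_E^2$.

Using \eqref{eq:solves} at $t$ and at $t_0$, we find $\mathfrak q_t(g,g)=-(\mathfrak q_t-\mathfrak q_{t_0})(g,v_0)$. So $\|g\|_E\leq2\eta\gamma^{-1}\|v_0\|_E$, by \eqref{eq:pert} and \eqref{eq:coer}. Therefore
\begin{align*}
 |F(t)-F(t_0)|&=|(\mathfrak q_t-\mathfrak q_{t_0})(v_0,v_0)+\mathfrak q_t(v_0,g)|\\
 &\leq(\eta+3\eta\gamma^{-1})\|v_0\|_E^2\leq4\eta\gamma^{-2}|F(t_0)|=\tfrac12|F(t_0)|.
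\end{align*}
By the open mapping theorem, the image of $D(t_0,r_1)$ under $\sin^2$ contains a disc $D(p_0,\varepsilon)$. This includes the cases $p_0=0$ and $p_0=1$.
\end{proof}

\section{Complex densities -- homogenisation}\label{s:hom}

It remains to let $N\to\infty$ and then $h\to0$. Both limits are taken with the normal family argument described in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
By \eqref{eq:apriori} and Theorem \ref{thm:finite}, the holomorphic functions $a_{nR}$, $n\geq4$, are uniformly bounded on $D(p_0,\varepsilon)\times S_\alpha$. By Montel's theorem, every subsequence has a locally uniformly convergent subsequence. By Lemma \ref{lem:conv}, every limit equals $\ah$ on $(D(p_0,\varepsilon)\cap[0,1])\times(0,1)$. The identity theorem, applied to one variable after the other, shows that all limits coincide. The common limit is the required extension, and \eqref{eq:uniform} follows from Theorem \ref{thm:finite}.
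\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p_0\in(p_c,1]$. We have $0\leq\ah(p_0,h)\leq1$ for $h\in(0,1)$. So by \eqref{eq:uniform} the functions $\ah(\cdot,h)$, $0<h<1$, are bounded by $3/2$ on $D(p_0,\varepsilon)$. For fixed $f$, the expectation in \eqref{eq:ahom} is continuous and non-decreasing in $h$. Interchanging the infima over $f$ and $h$, we see that $\ah(p,h)\to\ah(p,0)$ as $h\downarrow0$ for all $p\in[0,1]$. By Vitali's theorem, the convergence is locally uniform on $D(p_0,\varepsilon)$. The limit is a holomorphic extension of $\ah(\cdot,0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
Jensen's inequality gives $\ah(p,h)\geq h$, as well as $\ah(0,h)=h$ and $\ah(1,h)=1$.

(a) By \eqref{eq:uniform}, the function $\log(\ah(\cdot,h)/\ah(p_0,h))$ is holomorphic on $D(p_0,\varepsilon)$ and bounded by $\log2$. Cover $I$ with finitely many of the discs $D(p_0,\varepsilon/2)$ and apply Cauchy's estimates.

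(b) Let $p_0<p_c$. Part (a), with $k=1$ and $I=[0,p_0]$, gives $\ah(p_0,h)\leq\e^Ch$. So the functions $\ah(\cdot,h)/h$ are uniformly bounded on $D(p_0,\varepsilon)$. For $p\in[0,1]$ they are monotone in $h$, by \eqref{eq:ahom}. Vitali's theorem applies as before.

(c) Otherwise the proof of (a) would work for $I=[0,1]$. This would give $1=\ah(1,h)\leq\e^C\ah(0,h)=\e^Ch$ for all $h\in(0,1)$, which is impossible.
\end{proof}

\section{Proofs}\label{s:proofs}

\subsection{Results in Section \ref{s:fin}}

\begin{proof}[Proof of Lemma \ref{lem:conv}]
For real $h$, the function $u_\omega$ minimises the energy in $\ell+V_0$. Let $E'$ be the set of edges that do not meet $\partial\Lambda$. It contains $N'\coloneqq(N-2)(N-1)^{d-1}$ edges of each direction, and $|E\setminus E'|=O(N^{d-1})$. On $E'$ the configurations $\omega$ and $\omega^\circ$ agree. In this proof, $\omega$ is defined on all of $\Z^d$.

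Let $f$ be admissible in \eqref{eq:ahom}. Consider the function that equals $x_1+f(\tau_x\omega)$ on $\Lambda\setminus\partial\Lambda$ and $x_1$ on $\partial\Lambda$. Its expected energy on $E'$ is $N'$ times the expectation in \eqref{eq:ahom}. As $f$ is bounded, the other edges contribute $O(N^{d-1})$. Thus $\limsup_Na_N(p,h)\leq\ah(p,h)$.

Conversely, extend $\phi(\cdot,\omega)\coloneqq u_\omega-\ell$ by zero to $\Z^d$ and put
\[
 f(\omega)\coloneqq\frac1{N'}\sum_{x\in\Z^d}\phi(x,\tau_{-x}\omega).
\]
This function depends on finitely many edges, and
\[
 f(\tau_{\mathbf e_j}\omega)-f(\omega)=\frac1{N'}\sum_{x\in\Z^d}\nabla_{\{x,x+\mathbf e_j\}}\phi(\cdot,\tau_{-x}\omega).
\]
Therefore
\[
 \delta_{1j}+f(\tau_{\mathbf e_j}\omega)-f(\omega)=\frac1{N'}\sum_{x:\,\{x,x+\mathbf e_j\}\in E'}\nabla_{\{x,x+\mathbf e_j\}}u_{\tau_{-x}\omega}+\xi_j(\omega),
\]
where $\xi_j$ collects the edges of $E\setminus E'$. We have $\sum_e|\nabla_e\phi|^2=O(N^d/h)$ for every configuration. Shift invariance and the Cauchy--Schwarz inequality thus give $\E_p\xi_j^2=O(1/(hN))$. The state of $\{0,\mathbf e_j\}$ in $\omega$ is the state of $\{x,x+\mathbf e_j\}$ in $\tau_{-x}\omega$. Hence the triangle inequality and Jensen's inequality yield
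\[
 \ah(p,h)^{1/2}\leq\Big(\frac{N^d}{N'}\,a_N(p,h)\Big)^{1/2}+O\big((hN)^{-1/2}\big).
\]
Now let $N\to\infty$.
\end{proof}

\subsection{Results in Section \ref{s:abs}}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
For $A\in L(\mathcal V)$ we have $(U^{-1}AU)'=U^{-1}[A,K]U$, where $[A,K]=AK-KA$. Iterating this along the segment from $t_0$ to $t$ gives
\[
 U(t)^{-1}QU(t)-Q=\sum_{n\geq1}\int_{t_0}^t\int_{t_0}^{t_1}\!\cdots\int_{t_0}^{t_{n-1}}[\cdots[Q,K(t_1)],\ldots,K(t_n)]\,\dd t_n\cdots\dd t_1 .
\]
The series converges because $\mathcal V$ is finite-dimensional. We expand the integrand into the commutators
\[
 \Gamma=[\cdots[Q_e,K_{Y_1}(t_1)],\ldots,K_{Y_n}(t_n)]
\]
and write $W_i\coloneqq W_{Y_i}$ and $W\coloneqq W_1\cup\cdots\cup W_n$. Call $(Y_1,\ldots,Y_n)$ \emph{linked} if each $W_i$ with $i\geq2$ meets $W_1\cup\cdots\cup W_{i-1}$. By (a), $\Gamma=0$ unless $e\in W_1$ and the tuple is linked.

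Up to signs, $\Gamma$ is a sum of $2^n$ products, in which each $K_{Y_i}(t_i)$ stands once, to the left or to the right of $Q_e$. Move the left factors onto $w$. Since $e\in W$, assumption (b) gives
\[
 |\langle w,\Gamma v\rangle|\leq2^nk_{Y_1}\cdots k_{Y_n}\|w\|_W\|v\|_W .
\]
We sum over $e\in W_1$ and over all linked tuples, and apply the Cauchy--Schwarz inequality. This shows
\begin{equation}\label{eq:dyson}
 \big|\langle w,(U(t)^{-1}QU(t)-Q)v\rangle\big|\leq\|w\|_E\|v\|_E\sum_{n\geq1}\frac{(2|t-t_0|)^n}{n!}\max_{f\in E}\Sigma_n(f),
\end{equation}
where $\Sigma_n(f)$ is the sum of $|W_1|\,k_{Y_1}\cdots k_{Y_n}$ over all linked tuples with $f\in W$.

Put $W_0\coloneqq\{f\}$. For every tuple counted in $\Sigma_n(f)$ there is a tree on $\{0,\ldots,n\}$ such that the sets belonging to neighbouring vertices intersect. Fix a tree, root it at $0$, and let $c_i$ be the number of children of $i$. Then $c_0\geq1$ and $c_0+\cdots+c_n=n$.

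We sum over the $Y_i$ from the leaves to the root. For each child we choose an element of its parent's set that it contains, which gives the parent $i$ the factor $|W_i|^{c_i}$. We have $|W_i|^{c_i}\leq c_i!\,\kappa^{-c_i}\e^{\kappa|W_i|}$ and $|W_1|\leq\kappa^{-1}\e^{\kappa|W_1|}$. So by (c) the tree contributes at most
\[
 \kappa^{-1}\prod_{i=1}^nb\,c_i!\,\kappa^{-c_i}\leq(b/\kappa)^n\,c_1!\cdots c_n! .
\]
By Cayley's formula, there are $(n-1)!/((c_0-1)!\,c_1!\cdots c_n!)$ trees with given $c_0,\ldots,c_n$. There are at most $4^n$ such sequences. Hence $\Sigma_n(f)\leq n!\,(4b/\kappa)^n$. The series in \eqref{eq:dyson} is therefore dominated by a geometric series with ratio $8b|t-t_0|/\kappa\leq1/2$, and the claim follows.
\end{proof}

\subsection{Results in Section \ref{s:unknowns}}

Throughout this subsection let $\omega\sim_Y\omega'$. We abbreviate
\[
 \rho\coloneqq\rho_Y,\qquad Z\coloneqq E_8(Y),\qquad W\coloneqq W_Y,\qquad S\coloneqq\sum_{e\in W}|(M_\omega v)_e| .
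\]
In each of the two cases we prove part (a) of Proposition \ref{prop:geo} and the bound
\begin{equation}\label{eq:goal}
 |(M_{\omega'}v)_e|\leq6|W|S\qquad(e\in Z).
\end{equation}
By (a), this bound then holds for all $e\in W$. As $S\leq|W|^{1/2}\|M_\omega v\|_{\ell_2(W)}$, part (b) follows. Note that $R\rho$ is integer-valued and changes by at most $1$ between vertices at distance $1$.

\begin{proof}[Proof of Proposition \ref{prop:geo} in the subcritical case]
Let $\rho(x)=8$. By \eqref{eq:guard}, the cube $B_{z(x)}$ is good in both configurations. By \eqref{eq:ball}, the cluster of $x$ in $\Lambda$ then has diameter less than $L\leq R$. Consequently, in both $\omega^\circ$ and $\omega'^\circ$, a cluster meeting $\{\rho\geq8\}$ lies in $\{\rho>7\}$, and a cluster meeting $\{\rho\leq8\}$ lies in $\{\rho<9\}$.

The clusters of the first kind are therefore the same in both configurations. Both ends of an edge $e\notin Z$ satisfy $\rho\geq8$. This proves (a).

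If $\rho(x)\leq8$, then $x$ is joined to the first vertex of its cluster by a path in $\omega^\circ\cap W$. Hence
\begin{equation}\label{eq:sub}
 |(M_\omega v)_e-\nabla_ev|\leq2\sum_{f\in\omega^\circ\cap W}|\nabla_fv|\qquad(e\in Z),
\end{equation}
and the same holds for $\omega'$. Since $M_\omega v=\nabla v$ on $\omega^\circ$, we get $|\nabla_ev|\leq3S$ for $e\in Z$. Outside $Z$ the configurations agree, so $|\nabla_fv|\leq3S$ for all $f\in\omega'^\circ\cap W$. Now \eqref{eq:goal} is clear for $e\in Z\cap\omega'^\circ$. For $e\in Z\setminus\omega'^\circ$, inequality \eqref{eq:sub} for $\omega'$ gives
\[
 |(M_{\omega'}v)_e|\leq3S+6(|W|-1)S\leq6|W|S.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geo} in the supercritical case]
Let the \emph{collar} be the set of edges outside $Z$ that lie on a common unit square with an edge of $Z$. We use the following principle three times:
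\begin{equation}\label{eq:cut}
 \text{if }\nabla w=0\text{ on the collar, then }\1_Z\nabla w\text{ and }\1_{E\setminus Z}\nabla w\text{ are gradients.}
\end{equation}
Indeed, on a unit square that contains an edge of $Z$, the field $\1_Z\nabla w$ coincides with $\nabla w$. On every other unit square it vanishes. So its circulation around each unit square is zero. The unit squares generate all cycles of the box $\Lambda$, which proves \eqref{eq:cut}.

By Lemma \ref{lem:exits}(a), the pairs $(\omega^\circ,\tilde\omega)$ and $(\omega'^\circ,\tilde\omega')$ agree outside $E_3(Y)$. Every collar edge has an end $x$ with $\rho(x)=8+1/R$. By \eqref{eq:guard} and Lemma \ref{lem:exits}(b),
\begin{equation}\label{eq:collar}
 \text{the ends of each collar edge are joined by a path in }(\tilde\omega\cap W)\setminus E_3(Y).
\end{equation}

\emph{Step 1: $\hat\omega$ and $\hat\omega'$ agree outside $Z$.} Let $e\notin Z$ and $e\in\hat\omega\setminus\tilde\omega$. Let $w$ be the indicator function of the cluster of one end of $e$ in $\tilde\omega\cup\{f;\ f\prec e\}$. Then $\nabla_ew\neq0$, and $\nabla w=0$ on the collar by \eqref{eq:collar}. By \eqref{eq:cut}, $\1_{E\setminus Z}\nabla w$ is a gradient. It vanishes on $\tilde\omega'\cup\{f;\ f\prec e\}$, but not on $e$. So the ends of $e$ are not connected in this set, that is, $e\in\hat\omega'\setminus\tilde\omega'$. The converse follows by symmetry.

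\emph{Step 2: proof of (a).} Put $w\coloneqq P_\omega v-P_{\omega'}v$. By \eqref{eq:P}, we have $\nabla w=0$ on $\tilde\omega\setminus E_3(Y)$. By \eqref{eq:collar}, $\nabla w$ then vanishes on the collar, and so $\1_{E\setminus Z}\nabla w$ is a gradient. By \eqref{eq:P} and Step 1, this gradient vanishes on $\hat\omega$. As $\hat\omega$ connects all of $\Lambda$, it vanishes identically. Hence $\nabla P_\omega v=\nabla P_{\omega'}v$ outside $Z$, which gives (a).

\emph{Step 3: the ends of each $e\in Z$ are joined by a path in $\hat\omega\cap W$, and by a path in $\hat\omega'\cap W$.} Let $w$ be the indicator function of the cluster of one end of $e$ in $\hat\omega\cap W$. By \eqref{eq:collar} and \eqref{eq:cut}, $\1_Z\nabla w$ is a gradient. It vanishes on $\hat\omega$ because $Z\subseteq W$. So it vanishes identically, and $\nabla_ew=0$. The same argument applies to $\omega'$.

\emph{Step 4: proof of \eqref{eq:goal}.} By \eqref{eq:P}, we have $M_\omega v=\nabla v$ on all of $\hat\omega$. So Step 3 for $\omega$ gives $|\nabla_ev|\leq S$ for $e\in Z$. Together with Step 1, this shows $|\nabla_fv|\leq S$ for all $f\in\hat\omega'\cap W$. By \eqref{eq:P}, also $|\nabla_fP_{\omega'}v|\leq S$ for these $f$. Step 3 for $\omega'$ now gives $|\nabla_eP_{\omega'}v|\leq|W|S$ for $e\in Z$. Finally, $(M_{\omega'}v)_e$ is a convex combination of $\nabla_ev$ and $\nabla_eP_{\omega'}v$.
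\end{proof}

\section{Conclusion}\label{s:con}

We have shown that $p_c$ is the only singularity in $[0,1]$ of the effective conductivity of bond percolation on $\Z^d$. It is also the only real density that complex singularities of the two-component network can approach as $h\to0$ in a sector. The main step was to write a change of density as a holomorphic change of the conductivity which is small on gradients, relative to the degenerate energy. After that, the normal family argument of \cite{W22} carried the estimate to the homogenised limit.

The radius $\varepsilon$ depends on the scale $L$ at which cubes are good with high probability, and this scale diverges at $p_c$. Our proof gives no useful rate for $\varepsilon$ as $p_0\to p_c$. In particular, it says nothing about the critical exponent of the conductivity.

\end{document}
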